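\documentclass{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[french,english]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoreme}[theorem]{Th\'eor\`eme}
\numberwithin{equation}{section}

\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\gdim}{\operatorname{geom-dim}}
\newcommand{\adim}{\operatorname{approx-dim}}
\newcommand{\rest}{{\upharpoonright}}

\begin{document}
\title[Dimension and cohomology of Bernoulli relations]{Geometric dimension and higher cohomology of Bernoulli equivalence relations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{orbit equivalence, Bernoulli shift, geometric dimension, approximation, cohomology}

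\begin{abstract}
We prove that the orbit equivalence relation $\cR$ of a Bernoulli shift of a torsion-free cocompact lattice has geometric and approximate dimensions at least $d-r$, where $d$ and $r$ are the dimension and the rank of the symmetric space. In rank one both are equal to $d-1$. As a consequence, the geometric dimensions of two free p.m.p.\ actions of one group can be arbitrarily far apart. The bound comes from the cohomology of $\cR$: with countable coefficients, it is that of the group in all degrees below $d-r$. The same holds with circle coefficients in a smaller range. This computes $H^2(\cR,\T)$ for real hyperbolic lattices in dimension at least $6$ and for some Kazhdan groups.

\vskip 0.5\baselineskip
\noindent
\foreignlanguage{french}{Résumé. Dimension géométrique et cohomologie supérieure des relations de Bernoulli. Nous calculons, en degrés inférieurs à $d-r$, la cohomologie à coefficients dénombrables de la relation engendrée par un décalage de Bernoulli d'un réseau cocompact sans torsion. Nous en déduisons que la dimension géométrique peut varier arbitrairement d'une action libre à une autre d'un même groupe.}
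\end{abstract}

\maketitle

\selectlanguage{french}
\section{Version française abrégée}

On minore d'ordinaire la \emph{dimension géométrique} et la \emph{dimension approximative} d'une relation d'équivalence mesurée à l'aide de ses nombres de Betti $\ell^2$ \cite{Gab02}. Ceux-ci prennent la même valeur pour toutes les actions libres d'un groupe donné. Nous obtenons une minoration d'une autre nature, propre aux décalages de Bernoulli.

\begin{theoreme}
Soit $V$ une variété riemannienne fermée de dimension $d$, localement symétrique de type non compact et de rang $r$, ou bien produit de $r$ variétés fermées à courbure strictement négative. Soit $\cR$ la relation engendrée par un décalage de Bernoulli de $\Gamma=\pi_1(V)$. Pour tout $\Gamma$-module dénombrable $A$, l'application naturelle $H^j(\Gamma,A)\to H^j(\cR,A)$ est bijective si $j<d-r$ et injective si $j=d-r$. Les deux dimensions de $\cR$ valent au moins $d-r$.
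\end{theoreme}

En courbure strictement négative, elles valent donc exactement $d-1$. Pour un produit de $n$ variétés hyperboliques fibrées de dimension $3$, la minoration donne $2n$, alors qu'une autre action libre est de dimension géométrique au plus $n+1$. Nous calculons aussi $H^j(\cR,\T)$ en petits degrés. Toutes ces preuves reposent sur un même énoncé: en degré inférieur à $d-r$, un cocycle dont le support est de densité assez petite est un cobord.

\selectlanguage{english}
\section*{English version}

\section{Dimensions of Bernoulli shifts}

Let $\cR$ be a standard probability measure preserving (\emph{p.m.p.}) equivalence relation on $(X,\mu)$. Consider the Borel bundles $x\mapsto\Sigma_x$ of contractible simplicial complexes on which $\cR$ acts \emph{properly}, that is, with a Borel fundamental domain on the space of vertices. The smallest dimension of such a bundle is the \emph{geometric dimension} of $\cR$. An \emph{approximation} of $\cR$ is an increasing sequence of sub-relations whose union is $\cR$. The \emph{approximate dimension} is the smallest $k$ for which some approximation consists of relations of geometric dimension at most $k$.

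Both invariants are due to Gaboriau \cite[Section 5]{Gab02}. The geometric dimension does not increase under restriction to a Borel set, and it is unchanged if that set meets almost every class. Moreover
\begin{equation}\label{eq:dims}
\adim\cR\le\gdim\cR\le\adim\cR+1
\end{equation}
(see \cite{GT}; the second inequality is obtained with a mapping telescope).

If the $k$-th $\ell^2$-Betti number of $\cR$ is non-zero, both dimensions are at least $k$ \cite{Gab02}. For the fundamental group of a closed hyperbolic $d$-manifold this gives $d/2$ when $d$ is even, and nothing when $d$ is odd. In the other direction, Conley, Gaboriau, Marks and Tucker-Drob \cite{CGMT} proved that every free p.m.p.\ action of the fundamental group of a closed aspherical manifold of dimension $d\ge2$ has geometric dimension at most $d-1$. They showed that this is sharp for non-amenable groups when $d=3$. Gaboriau and Tucker-Drob \cite{GT} found groups for which the approximate dimension takes two consecutive values, and left open whether the geometric dimension can depend on the free action.

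\medskip
\noindent\emph{Standing assumptions.} From now on $V$ is a closed connected Riemannian manifold of dimension $d$ which is
\begin{itemize}
\item either locally symmetric of non-compact type and of real rank $r$,
\item or a product of $r$ closed manifolds of negative sectional curvature.
\end{itemize}
We set $\Gamma=\pi_1(V)$ and $m=d-r$. In the first case, $m$ is the dimension of the Furstenberg boundary. We let $\Gamma\curvearrowright(X,\mu)=(X_0,\mu_0)^\Gamma$ be a Bernoulli shift with any non-trivial standard base, and $\cR$ its orbit equivalence relation.

\begin{theorem}[Dimension of Bernoulli shifts]\label{th:dim}
We have
\[
d-r\le\adim\cR\le\gdim\cR\le d-1 .
\]
In particular, both dimensions are equal to $d-1$ when $V$ is negatively curved.
\end{theorem}

The lower bound is specific to the Bernoulli shift, and other actions can have much smaller dimension.

\begin{theorem}[Dependence on the action]\label{th:gap}
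Let $\Lambda$ be the fundamental group of a closed hyperbolic $3$-manifold which fibers over the circle, and let $n\ge2$. The Bernoulli shifts of $\Lambda^n$ have geometric and approximate dimensions at least $2n$. The same group has a free ergodic p.m.p.\ action of geometric dimension at most $n+1$ and approximate dimension at most $n$.
\end{theorem}

Such manifolds exist \cite{Jor}. So the geometric dimension depends on the action, by an arbitrarily large amount. We do not determine the exact dimension of $\cR$ when $r\ge2$, nor the minimum over all free actions of $\Gamma$.

\section{Cohomology of Bernoulli shifts}

For a Polish $\Gamma$-module $A$, let $L^0(X,A)$ be the $\Gamma$-module of measurable maps $X\to A$ modulo null sets, and put
\[
H^j(\cR,A)=H^j\big(\Gamma,L^0(X,A)\big).
\]
When $\Gamma$ acts trivially on $A$, these are the cohomology groups of Feldman and Moore \cite{FM}. The constant maps induce a \emph{natural map} $H^j(\Gamma,A)\to H^j(\cR,A)$.

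Degree one is the subject of Popa's cocycle superrigidity theorems, which cover the Bernoulli shifts of Kazhdan groups and of non-amenable products \cite{PS,Pop07,Pop08}. Popa asked for analogous computations in higher degrees, and in particular whether $H^2(\cR,\T)=H^2(\Gamma,\T)$ for Bernoulli shifts of Kazhdan groups. Jiang \cite{Jia} showed that this fails for some Kazhdan groups. We know of no earlier computation for Bernoulli shifts in degree at least two, apart from vanishing above the geometric dimension.

\begin{theorem}[Countable coefficients]\label{th:count}
For every countable $\Gamma$-module $A$, the natural map $H^j(\Gamma,A)\to H^j(\cR,A)$ is bijective for $j<m$ and injective for $j=m$.
\end{theorem}

In rank one the range of injectivity is optimal, since $H^d(\Gamma,\Z/2\Z)\ne0$ while $H^d(\cR,\Z/2\Z)=0$ by \cite{CGMT} and Lemma~\ref{lem:vanish} below.

Suppose now that $V$ is locally symmetric, and use an Iwasawa decomposition to identify its universal cover $\tilde V$ with a solvable group $N\exp(\mathfrak a)$. Let $\xi\in\mathfrak a$ be the unit vector at which the sum of the positive roots, counted with multiplicity, is maximal. It is a regular vector. Let $\lambda_1\ge\dots\ge\lambda_m>0$ be the values of the positive roots at $\xi$, repeated according to multiplicity. Their sum $h$ is the volume entropy: a ball of radius $s$ in $\tilde V$ has volume $e^{(h+o(1))s}$.

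\begin{theorem}[Circle coefficients]\label{th:circle}
If $V$ is locally symmetric, $j\ge1$ and $\lambda_1+\dots+\lambda_j<h/2$, then the natural maps
\[
H^j(\Gamma,\R)\to H^j(\cR,\R)\qquad\text{and}\qquad H^j(\Gamma,\T)\to H^j(\cR,\T)
\]
are bijective.
\end{theorem}

For a real hyperbolic manifold the condition reads $j<(d-1)/2$. For a quaternionic hyperbolic manifold of dimension $4n$, the $\lambda_i$ are proportional to $(2,2,2,1,\dots,1)$ and the condition for $j=2$ reads $4<2n+1$. Hence
\[
H^2(\cR,\T)=H^2(\Gamma,\T)
\]
for all torsion-free cocompact lattices in $\mathrm{SO}(d,1)$, $d\ge6$, and in $\mathrm{Sp}(n,1)$, $n\ge2$. The latter are Kazhdan groups, so Popa's question has a positive answer for them.

\section{Sparse cocycles}

Fix a smooth triangulation of $V$. Let $\cT$ be its lift to $\tilde V$ and let $Y$ be the dual cell decomposition. The group $\Gamma$ is torsion-free and acts freely and cocompactly on the contractible complex $Y$. Let $D_j$ be a set of representatives of the orbits of $j$-cells. We write $o$ for the identity of $\Gamma$, $\delta$ for the coboundary, and $C$ for constants depending only on these data. A \emph{random} object always means a measurable $\Gamma$-equivariant function of $x\in X$.

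By a \emph{norm} on an abelian group we mean a symmetric subadditive function with $|0|=0$ and
\[
|a|\ge1\quad\text{for all }a\ne0 .
\]
The \emph{discrete norm} is $|a|=\one_{a\ne0}$. For a finitely supported cochain we put $|c|=\sum_\sigma|c(\sigma)|$. A \emph{field of normed groups} is a standard Borel bundle $x\mapsto A_x$ of normed abelian groups, with a Borel action of $\Gamma$ by isometric isomorphisms $A_x\to A_{gx}$. A \emph{random $j$-cochain} is a measurable family $c_x\in C^j(Y,A_x)$ with $c_{gx}(g\sigma)=g\,c_x(\sigma)$, and its size is
\[
\|c\|=\sum_{\sigma\in D_j}\E|c(\sigma)| .
\]
For the discrete norm this is the density of the support. For a constant field $A$, random cochains compute $H^*(\cR,A)$.

All our results follow from the next statement. It is a higher-degree counterpart of the effective non-approximability theorem of \cite{GT}. It is also a measured analogue of the cosystolic inequalities for high-dimensional expanders \cite{Gro10,KKL}.

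\begin{theorem}[Effective triviality of sparse cocycles]\label{th:sparse}
There are $\epsilon_0>0$ and $C_0<\infty$ with the following property. For $0\le j<m$ and any field of normed groups, every random $j$-cocycle $c$ with $\|c\|\le\epsilon_0$ is the coboundary of a random cochain $u$ with $\|u\|\le C_0\|c\|$.
\end{theorem}

For $j=0$ the conclusion means that $c=0$. The proof has a geometric ingredient and a probabilistic one. The first is the linear isoperimetric inequality above the rank (Gromov \cite{Gro93}, Leuzinger \cite{Leu}). We need it for all normed coefficient groups, so we give the argument, which uses the projections of Federer and Fleming \cite{FF}.

\begin{lemma}[Linear filling]\label{lem:fill}
Let $0\le j\le m$ and let $A$ be a normed abelian group. Every finitely supported cocycle $z\in C^j(Y,A)$ is the coboundary of a cochain $u$ with $|u|\le C|z|$. One can take $u(\tau)=\sum_\sigma n_{\tau\sigma}z(\sigma)$, where $(n_{\tau\sigma})$ is an integer matrix with finitely many non-zero entries.
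\end{lemma}

\begin{proof}
There is a $C^1$ flow $(\phi_t)$ of constant speed on $\tilde V$ and some $a>0$ such that, for $t\ge0$, all singular values of $d\phi_t$ are at most $1$ and all but $r$ of them are at most $e^{-at}$. In the symmetric case, take right multiplication by $\exp(t\xi)$ on $N\exp(\mathfrak a)$. The singular values are then the $e^{-t\lambda_i}$ and $r$ times the value $1$. In the product case, flow in each factor along the geodesics asymptotic to a point at infinity \cite{HI}.

By duality, $z$ is a simplicial $k$-cycle of $\cT$ with $k=d-j\ge r$, and we must fill it. If $k=d$ then $z=0$, so assume $k<d$. Let $K$ be the finite $k$-complex supporting $z$, and let $\Psi$ be any Lipschitz contraction of $K$ in $\tilde V$. Contract $K$ by flowing for a time $T$ and then applying $\phi_T\circ\Psi$. This defines a Lipschitz map $\Phi$ from the cone over $K$ to $\tilde V$. Since $k+1>r$, the map $\phi_t$ multiplies $(k+1)$-volumes by at most $e^{-at}$. So the cone over a $k$-simplex $\sigma$ is mapped with $(k+1)$-volume, counted with multiplicity, at most
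\[
C\int_0^Te^{-at}\,dt+e^{-aT}\operatorname{vol}\big(\Psi|_{\operatorname{cone}(\sigma)}\big).
\]
For large $T$ this is at most a constant $C$, for all $\sigma$ in $K$.

For $l=d,d-1,\dots,k+2$ in turn, compose $\Phi$ with the radial projection of each $l$-simplex onto its boundary, from a center $y$ chosen uniformly in a fixed small ball around the barycenter. The image is compact and has $l$-measure zero, so almost surely it misses the centers and the map stays Lipschitz. The projection multiplies $(k+1)$-volume at a point $y'$ by at most $C|y'-y|^{-(k+1)}$. This factor has bounded mean in $y$ because $k+1<l$. We end with a map $\Phi'$ into the $(k+1)$-skeleton, equal to the inclusion on $K$, under which each cone has expected volume at most $C$.

Choose a uniform point in each $(k+1)$-simplex $\tau$, and let $n_{\tau\sigma}$ be the degree at this point of the restriction of $\Phi'$ to the cone over $\sigma$. By the area formula, $\sum_\tau|n_{\tau\sigma}|$ has expectation at most $C$. The cone over $z$ has boundary $z$. Its image in $H_{k+1}(\cT^{(k+1)},\cT^{(k)};A)$ is therefore a simplicial chain $u$ with boundary $z$, and $u(\tau)=\sum_\sigma n_{\tau\sigma}z(\sigma)$. The expectation of $|u|$ is at most $C|z|$, so some choice satisfies the required bound.
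\end{proof}

The second ingredient says that sparse random sets can be cut into finite pieces at small cost. For indicator functions on exact groups this is a theorem of Fr\k{a}czyk \cite[Theorem 1.9]{Fra}. We need a weighted version, and give a direct proof using F\"ollmer's drift \cite{Fol}.

\begin{lemma}[Cutting sparse sets]\label{lem:cut}
Let $S\subset\Gamma$ be finite and symmetric, and let $\epsilon>0$. There is $p_0>0$ such that, for every integrable random function $w:\Gamma\to[0,\infty)$ with $\Prob(w(o)\ne0)\le p_0$, there is a random partition $\sim$ of $\Gamma$ into finite pieces with
\[
\sum_{s\in S}\E\big[\min(w(o),w(s))\,\one_{o\not\sim s}\big]\le\epsilon\,\E w(o).
\]
\end{lemma}

\begin{proof}
Let $U\subset\Gamma$ be a random set of density $p=\Prob(o\in U)\in(0,1/8)$. For $P\subset U$, let $\partial_UP$ be the set of $(g,s)\in P\times S$ with $gs\in U\setminus P$. Put $\eta(p)=3|S|/\sqrt{\log(1/8p)}$.

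\smallskip
\emph{Step 1: with positive probability, $U$ contains a finite set $P\ne\emptyset$ with $|\partial_UP|\le\eta(p)|P|$.}
This only concerns the law of $U$. Every Bernoulli shift is a factor of the one whose base is Wiener space, so we may assume that $U$ is a function of independent Brownian motions $(\beta^v_t)_{t\in[0,1]}$, $v\in\Gamma$. Let $(\mathcal F_t)$ be their filtration. The martingale $M^g_t=p+\Prob(g\in U\mid\mathcal F_t)$ takes values in $[p,1+p]$ and can be written
\[
dM^g_t=M^g_t\sum_v u_t(g,v)\,d\beta^v_t ,
\]
with $u_t$ predictable and equivariant. We view $u_t(g)=u_t(g,\cdot)$ as a vector of $\ell^2(\Gamma)$.

The function $\psi(y)=(y+p)\log y$ satisfies $y^2\psi''(y)=y-p$. Also $\psi(2p)=3p\log 2p$ and $\E\psi(M^o_1)\ge2p\log p$. It\^o's formula gives
\begin{equation}\label{eq:ito1}
\E\int_0^1\one_{o\in U}\|u_t(o)\|_2^2\,dt=2\big(\E\psi(M^o_1)-\psi(2p)\big)\ge2p\log(1/8p).
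\end{equation}
Next, the process $G_t=(M^o_tM^s_t)^{1/2}$ starts at $2p$ and has drift $-\frac18G_t\|u_t(o)-u_t(s)\|_2^2$. Since $\Prob(o,s\in U\mid\mathcal F_t)\le G_t$, we obtain
\begin{equation}\label{eq:ito2}
\E\int_0^1\one_{o,s\in U}\|u_t(o)-u_t(s)\|_2^2\,dt\le16p .
\end{equation}

Define $f_t:U\to\R$ by $f_t(g)=u_t(g,o)$. Let $\mathcal D(f)=\sum(f(g)-f(gs))^2$, the sum being over the $(g,s)\in U\times S$ with $gs\in U$. By equivariance, the left side of \eqref{eq:ito1} is $\E\int\|f_t\|_2^2\,dt$, and it is finite. Likewise, summing \eqref{eq:ito2} over $S$ gives $\E\int\mathcal D(f_t)\,dt\le16|S|p$. So with positive probability there is a non-zero $f\in\ell^2(U)$ with $\mathcal D(f)\le8|S|\,\|f\|_2^2/\log(1/8p)$. By Cauchy--Schwarz,
\begin{align*}
2\int_0^\infty\big|\partial_U\{f^2>a\}\big|\,da&=\sum|f(g)^2-f(gs)^2|\le2\sqrt{|S|\,\mathcal D(f)}\,\|f\|_2\\
&\le2\eta(p)\int_0^\infty\big|\{f^2>a\}\big|\,da .
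\end{align*}
One of the level sets $\{f^2>a\}$ is as required.

\smallskip
\emph{Step 2: $U$ has a random partition into finite pieces with
\[
\sum_{s\in S}\Prob(o,s\in U,\ o\not\sim s)\le2\eta(p)\,p .
\]}
By Step 1, some fixed finite set $P$ works on an event $B\subset X$ of positive measure. As the action is free, we may shrink $B$ so that the translates $gP$ with $g^{-1}x\in B$ are disjoint. Declare them to be pieces. They cover a set of density $|P|\mu(B)$, and the pairs $(g,gs)$ that they separate in $U$ have density at most $2\eta(p)|P|\mu(B)$. The rest of $U$ has smaller density, so the same argument applies to it. Repeating this along the countable ordinals exhausts $U$.

\smallskip
\emph{Step 3: weights.} Choose $R>1$ with $2|S|/\log R\le\epsilon/2$. For $\vartheta\in[0,1)$, divide the support of $w$ into the layers
\[
U_k=\{g:R^{k+\vartheta}\le w(g)<R^{k+1+\vartheta}\},\qquad k\in\Z .
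\]
If $\vartheta$ is uniform, two values $0<a\le a'$ fall in different layers with probability at most $\log(a'/a)/\log R$. Moreover $a\log(a'/a)\le a'$. So for some $\vartheta$, the pairs lying in different layers contribute at most $2|S|\,\E w(o)/\log R\le\frac\epsilon2\E w(o)$ to the sum in the statement. Partition each layer by Step 2, and make the points where $w=0$ into singletons. The pairs separated inside the layers contribute at most $2\eta(p_0)R\,\E w(o)$, which is at most $\frac\epsilon2\E w(o)$ for small $p_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sparse}]
Let $S$ be the finite symmetric set of those $s\in\Gamma$ for which some $(j+1)$-cell has a face in $D_j$ and a face in $sD_j$. Put $w(g)=\sum_{\sigma\in gD_j}|c(\sigma)|$. Then $\Prob(w(o)\ne0)\le\E w(o)=\|c\|$. Given $\epsilon>0$, if $\epsilon_0$ is small enough, Lemma~\ref{lem:cut} provides a partition. For each piece $P$, let $c_P$ be the cochain equal to $c$ on $PD_j$ and to $0$ elsewhere.

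We have $\delta c_P=-\delta(c-c_P)$. So the value of $\delta c_P$ on a cell is bounded both by the norms of $c$ on its faces in $PD_j$ and by the norms of $c$ on its other faces. Hence
\begin{equation}\label{eq:bdry}
|\delta c_P|\le C\sum_{g\in P,\ s\in S,\ gs\notin P}\min(w(g),w(gs)).
\end{equation}
Since $j+1\le m$, we can apply Lemma~\ref{lem:fill} first to $\delta c_P$ and then in degree $j$. This gives finitely supported cochains $b_P$ and $u_P$ with
\begin{align*}
\delta b_P&=\delta c_P, & |b_P|&\le C|\delta c_P|,\\
\delta u_P&=c_P-b_P, & |u_P|&\le C(|c_P|+|b_P|).
\end{align*}
These choices can be made measurably and equivariantly. Indeed, $\Gamma$ acts freely on its non-empty finite subsets. For $P$ in a set of orbit representatives, use the first suitable integer matrices in a fixed enumeration, and then translate.

Put $b=\sum_Pb_P$ and $u=\sum_Pu_P$, and let $P(o)$ be the piece containing $o$. By mass transport and \eqref{eq:bdry},
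\[
\sum_{\sigma\in D_j}\E\sum_P|b_P(\sigma)|=\E\frac{|b_{P(o)}|}{|P(o)|}\le C\epsilon\|c\| ,
\]
and the corresponding quantity for $u$ is at most $C(1+\epsilon)\|c\|$. Non-zero elements have norm at least $1$, so both sums have almost surely finitely many non-zero terms at each cell. Fix $\epsilon\le1$ with $C\epsilon\le1/2$. We have obtained
\[
c=\delta u+b,\qquad\|u\|\le2C\|c\|,\qquad\|b\|\le\|c\|/2 .
\]
Now $b$ is again a cocycle, and we iterate. The successive cochains $u$ have summable sizes, so their sum is finite at each cell. It has size at most $4C\|c\|$ and its coboundary is $c$.
\end{proof}

The case $j=1$ concerns approximations. Recall from \cite{GT} that $\cR$ is \emph{non-approximable} if, for every approximation $(\cR_n)$, there are $n$ and a non-negligible set $B$ with $\cR_n\rest B=\cR\rest B$.

\begin{corollary}[Approximations]\label{cor:approx}
If $m\ge2$ then $\cR$ is non-approximable, and $\adim\cR=\gdim\cR$.
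\end{corollary}

\begin{proof}
Fix $n$. Declare $g,g'\in\Gamma$ equivalent at $x$ if $(g^{-1}x,g'^{-1}x)\in\cR_n$. Let $A_x$ be the free abelian group on the classes, with the discrete norm. Define a random $0$-cochain $a$ by sending the vertices of $gD_0$ to the class of $g$. As $n\to\infty$ we have $\|\delta a\|\to0$. So for large $n$, Theorem~\ref{th:sparse} gives $u$ with $\delta u=\delta a$ and $\|u\|<1$. Then $a_x-u_x$ is constant on the vertices of $Y$.

Fix $\sigma\in D_0$ and let $B=\{x:u_x(\sigma)=0\}$, a set of positive measure. If $x$ and $g^{-1}x$ are in $B$, then $u_x(\sigma)=u_x(g\sigma)=0$, so $a_x(\sigma)=a_x(g\sigma)$ and $(x,g^{-1}x)\in\cR_n$. Thus $\cR_n\rest B=\cR\rest B$. Since $\cR$ is ergodic, $\gdim\cR=\gdim(\cR_n\rest B)\le\gdim\cR_n$.
\end{proof}

\section{From sparse cocycles to cohomology and dimension}

Let $Z=[0,1]^\Gamma$. A measure preserving map $\theta:[0,1]\to[0,1]$, invertible or not, acts coordinatewise and defines an equivariant map $\theta^\Gamma:Z\to Z$. We shall deform these maps to the identity, in the spirit of Popa's malleability \cite{Pop07}. The following lemma replaces the weak mixing argument used in degree one.

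\begin{lemma}[Descent]\label{lem:descent}
Let $A$ be a Polish $\Gamma$-module and $n\ge1$. Suppose that every $\theta^\Gamma$ acts as the identity on $H^j(\Gamma,L^0(Z,A))$ for all $j<n$. Then $H^j(\Gamma,A)\to H^j(\cR,A)$ is bijective for $j<n$ and injective for $j=n$.
\end{lemma}

\begin{proof}
Let $X'$ be either $X$ or a point, and put $L_k=L^0(X'\times Z^{k+1},A)$. The alternating sums of the maps which omit a $Z$-coordinate form a complex of $\Gamma$-modules
\[
0\to L^0(X',A)\to L_0\to L_1\to\cdots .
\]
It is exact: by Fubini's theorem, freezing the first $Z$-coordinate of a cocycle at a generic value gives a primitive. So there is a first quadrant spectral sequence
\[
E_1^{k,j}=H^j(\Gamma,L_k)\ \Longrightarrow\ H^{k+j}(\Gamma,L^0(X',A)).
\]

Each $X'\times Z^{k+1}$ is a Bernoulli shift with atomless base. Identify it with $Z$ through an isomorphism of the bases. Omitting a coordinate then becomes a map $\theta^\Gamma$. Hence, for $j<n$, the differential $E_1^{k,j}\to E_1^{k+1,j}$ is zero for even $k$ and the identity for odd $k$. It follows that $E_2^{0,j}=E_1^{0,j}$ and $E_2^{k,j}=0$ for $k>0$ and $j<n$. Therefore the edge map
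\[
H^j(\Gamma,L^0(X',A))\to H^j(\Gamma,L^0(X'\times Z,A))
\]
is bijective for $j<n$ and injective for $j=n$.

Finally, consider the maps
\[
H^j(\Gamma,A)\to H^j(\cR,A)\to H^j(\Gamma,L^0(X\times Z,A)).
\]
The second is the edge map for $X'=X$. Since $X\times Z\cong Z$, the composite is the edge map for $X'$ a point. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:count}]
Give $A$ the discrete norm. For a measure preserving map $\theta$ and $t\in[0,1]$, define
\[
\theta_t(y)=t\,\theta(y/t)\ \text{ if }y<t,\qquad\theta_t(y)=y\ \text{ otherwise}.
\]
This is a path of measure preserving maps from the identity to $\theta$, continuous for convergence in measure. For every measurable $f:Z\to A$, the path $t\mapsto f\circ\theta_t^\Gamma$ is then continuous in measure. This is clear when $f$ is a step function of finitely many coordinates, and the general case follows by approximation.

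Let $c$ be a random $j$-cocycle over $Z$, with $j<m$. The path of cocycles $t\mapsto c\circ\theta_t^\Gamma$ is continuous for $\|\cdot\|$. By Theorem~\ref{th:sparse}, applied to $Z$, its cohomology class is locally constant. So $c\circ\theta^\Gamma$ is cohomologous to $c$, and Lemma~\ref{lem:descent} applies with $n=m$.
\end{proof}

\begin{lemma}[Vanishing above the dimension]\label{lem:vanish}
If $j>\gdim\cR$, then $H^j(\cR,A)=0$ for every countable $\Gamma$-module $A$.
\end{lemma}

\begin{proof}
Let $x\mapsto\Sigma_x$ be a proper contractible bundle of dimension less than $j$. The group $\Gamma$ acts freely on the Borel space of its simplices, with a Borel fundamental domain. The complexes $Y$ and $\Sigma_x$ are both acyclic. So the usual induction on the degree yields random chain maps
\[
f_x:C_*(Y)\to C_*(\Sigma_x),\qquad f'_x:C_*(\Sigma_x)\to C_*(Y),
\]
and a random homotopy $\kappa_x$ with $\mathrm{id}-f'_xf_x=\partial\kappa_x+\kappa_x\partial$. At each step one chooses, on a fundamental domain, a finite chain with prescribed boundary. There are countably many candidates, so the choice can be made measurable. In degree $j$ we have $f_x=0$. Hence every random $j$-cocycle $c$ satisfies $c_x=\delta(c_x\circ\kappa_x)$.
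\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:dim}]
The upper bound is that of \cite{CGMT}. For the lower bound, consider the countable module $A=\partial C_m(Y)\subset C_{m-1}(Y)$ and the cocycle $\partial:C_m(Y)\to A$. If it were a coboundary, then $C_{m-1}(Y)/A$ would be projective and $\Gamma$ would have cohomological dimension at most $m-1$. This dimension is $d$, so $H^m(\Gamma,A)\ne0$. By Theorem~\ref{th:count}, $H^m(\cR,A)\ne0$. By Lemma~\ref{lem:vanish}, $\gdim\cR\ge m$.

If $m\ge2$, Corollary~\ref{cor:approx} gives the same bound for the approximate dimension. If $m=1$, the bound says that $\cR$ is not hyperfinite, which holds because $\Gamma$ is non-amenable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:gap}]
The group $\Gamma=\Lambda^n$ satisfies the standing assumptions with $d=3n$ and $r=n$. So the first assertion follows from Theorem~\ref{th:dim}.

Let $F$ be the commutator subgroup of the fundamental group of the fiber. It has infinite index in a surface group, so it is free. It is normal in $\Lambda$, and $Q=\Gamma/F^n$ is solvable. Take a free ergodic p.m.p.\ action $Q\curvearrowright X_Q$. The diagonal action of $\Gamma$ on $X\times X_Q$ is free and ergodic; let $\mathcal S$ be its orbit equivalence relation.

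By the theorem of Ornstein and Weiss \cite{OW}, the relation of $Q$ has an approximation by relations $\mathcal Q_i$ with finite classes. Let $\mathcal S_i$ consist of the pairs in $\mathcal S$ whose $X_Q$-coordinates are $\mathcal Q_i$-equivalent. Then $(\mathcal S_i)$ is an approximation of $\mathcal S$. If $B_i$ is a Borel transversal of $\mathcal Q_i$, then $X\times B_i$ meets every $\mathcal S_i$-class, and the restriction of $\mathcal S_i$ to it is generated by a free action of $F^n$. This group acts freely on a product of $n$ trees, so $\gdim\mathcal S_i\le n$. Thus $\adim\mathcal S\le n$, and $\gdim\mathcal S\le n+1$ by \eqref{eq:dims}.
\end{proof}

\section{Circle coefficients}

In this section $V$ is locally symmetric, $j\ge1$, and
\[
\lambda:=\lambda_1+\dots+\lambda_j<h/2 .
\]
As the $\lambda_i$ are non-increasing, this forces $2j<m$, and so $j+1<m$. All random cochains are real valued and defined over $Z$. The difficulty is that a cocycle which is small in measure need not have small support.

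\begin{lemma}[Integrable representatives]\label{lem:L1}
Every random $j$-cocycle $c$ is cohomologous to an integrable one.
\end{lemma}

\begin{proof}
Let $\epsilon>0$ be small. Truncating at a high level, write $c=a+b$, where $a$ is bounded and the supports of $b$ and $\delta b$ have density less than $\epsilon$. The $(j+1)$-cocycle $z=\delta a=-\delta b$ is bounded. For $\alpha\ge0$, give $\R$ the norm $|y|_\alpha=\one_{y\ne0}+\alpha|y|$. For small $\alpha>0$ we have $\|z\|\le\epsilon$ in this norm.

Since $j+1<m$, Theorem~\ref{th:sparse} gives $u$ with $\delta u=z$ and $\|u\|\le C_0\epsilon$. So $u$ is integrable and its support has density at most $C_0\epsilon$. Now $c=(a-u)+(b+u)$ is a sum of two cocycles. The first is integrable. The second is a coboundary, by Theorem~\ref{th:sparse} with $\alpha=0$.
\end{proof}

The next proof integrates forms along the flow $\phi_t$, as Pansu \cite{Pan} does for $L^p$-cohomology. That operation is not $\Gamma$-equivariant. We restore equivariance by using a different translate of the flow for each coordinate of the Bernoulli shift.

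\begin{lemma}[Integrable cocycles]\label{lem:mart}
Every integrable random $j$-cocycle $c$ is cohomologous to the constant cocycle $\E c$.
\end{lemma}

\begin{proof}
The complexes $Y$ and $\cT$ are related by equivariant chain equivalences, which preserve integrability. So we may work with cochains on $\cT$.

\smallskip
\emph{Step 1: deterministic operators.} Let $\mathcal W$ be Whitney's map from cochains to forms, built from an equivariant smooth partition of unity subordinate to the open stars. Compactly supported smooth currents form a resolution of $\R$. So there is an equivariant chain map from $C_*(\cT,\R)$ to these currents which sends vertices to probability densities. Let $\mathcal I$ be the dual map from forms to cochains. Both maps commute with differentials, and
\[
|\mathcal Wf(y)|\le C\sum_{\operatorname{dist}(\sigma,y)\le C}|f(\sigma)|,\qquad
|\mathcal I\omega(\tau)|\le C\int_{\operatorname{dist}(y,\tau)\le C}|\omega(y)|\,dy .
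\]
The composite $\mathcal I\mathcal W$ is dual to an equivariant, augmentation preserving chain endomorphism of the free resolution $C_*(\cT,\R)$. It therefore acts as the identity on $H^j(\Gamma,L^0(Z,\R))$.

Let $\phi_s$ be right multiplication by $\exp(s\xi)$. For $v\in\Gamma$, put $\phi^v_s=v\phi_sv^{-1}$ and let $\iota_v$ be the interior product with the generator of this flow. For $n\in\mathbb N$, define operators on $j$-cochains by
\[
T^v_n=\mathcal I\,(\phi^v_{-n})^*\,\mathcal W,\qquad
K^v_n=\int_n^{n+1}\mathcal I\,\iota_v\,(\phi^v_{-s})^*\,\mathcal W\,ds .
\]
By Cartan's formula, $T^v_n-T^v_{n+1}=\delta K^v_n$ on cocycles.

For $s\ge0$, pulling back by $\phi^v_{-s}$ multiplies the norm of a $j$-form by at most $e^{\lambda s}$, and $\phi^v_{-s}$ has Jacobian $e^{hs}$. The flow has unit speed and $\phi^v_s$ is $1$-Lipschitz. A change of variables thus shows that, when $O^v_n$ is either $T^v_n$ or $K^v_n$,
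\begin{equation}\label{eq:kernel}
|O^v_nf(\tau)|\le Ce^{(\lambda-h)n}\sum_{\sigma:\ \operatorname{dist}(\phi^v_n\sigma,\tau)\le C}|f(\sigma)| .
\end{equation}

\smallskip
\emph{Step 2: martingale representation.} Identify the base of $Z$ with Wiener space, as in Lemma~\ref{lem:cut}, and write
\[
c(\sigma)=\E c(\sigma)+\sum_v\int_0^1\Delta_{v,t}(\sigma)\,d\beta^v_t .
\]
This representation is unique and linear. So $\Delta$ is equivariant, and almost every $\Delta_{v,t}$ is a cocycle. Let $\|\cdot\|_{\mathcal H}$ be the norm of $\mathcal H=\ell^2(\Gamma,L^2[0,1])$ in the variables $(v,t)$. By Doob's weak type inequality and the Burkholder--Davis--Gundy inequality \cite{RY},
\[
\E\|\Delta(\sigma)\|_{\mathcal H}^q<\infty\qquad\text{for }0<q<1 .
\]

Let $a_n(\sigma,\tau)$ be the $\mathcal H$-norm of the part of $\Delta(\sigma)$ indexed by those $v$ with $\operatorname{dist}(\phi^v_n\sigma,\tau)\le C$. For given $\sigma$ and $v$, boundedly many $\tau$ satisfy this condition. Hence $\sum_\tau a_n(\sigma,\tau)^2\le C\|\Delta(\sigma)\|_{\mathcal H}^2$. All these $\tau$ lie within distance $n+C$ of $\sigma$, so the sum has at most $e^{(h+o(1))n}$ non-zero terms. H\"older's inequality gives
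\[
\sum_\tau a_n(\sigma,\tau)^q\le e^{(1-q/2)(h+o(1))n}\,\|\Delta(\sigma)\|_{\mathcal H}^q .
\]
By \eqref{eq:kernel} and the subadditivity of $y\mapsto y^q$,
\[
\big\|(O^v_n\Delta_{v,t}(\tau))_{v,t}\big\|_{\mathcal H}^q\le Ce^{q(\lambda-h)n}\sum_\sigma a_n(\sigma,\tau)^q .
\]
Take expectations and exchange the roles of $\sigma$ and $\tau$ by mass transport. We obtain
\[
\E\big\|(O^v_n\Delta_{v,t}(\tau))_{v,t}\big\|_{\mathcal H}^q
\le\exp\Big(n\big[q(\lambda-h)+(1-q/2)h+o(1)\big]\Big).
\]
As $q\to1$ the main term in the bracket tends to $\lambda-h/2<0$. So, for $q$ close to $1$, these expectations are summable in $n$.

\smallskip
\emph{Step 3: the primitive.} Almost surely, for every $\tau$, the series $\sum_nK^v_n\Delta_{v,t}(\tau)$ converges in $\mathcal H$ and $T^v_n\Delta_{v,t}(\tau)$ tends to $0$ in $\mathcal H$. The sum of the series is predictable, because the operators are deterministic. We may therefore define
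\[
u(\tau)=\sum_v\int_0^1\Big(\sum_nK^v_n\Delta_{v,t}(\tau)\Big)\,d\beta^v_t .
\]
This cochain is equivariant, since $K^{gv}_n=gK^v_ng^{-1}$. The integrand of $\delta u$ telescopes to $T^v_0\Delta_{v,t}=\mathcal I\mathcal W\Delta_{v,t}$. Hence $\delta u=\mathcal I\mathcal W(c-\E c)$, which is cohomologous to $c-\E c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:circle}]
The two lemmas apply in every degree $1\le i\le j$. Together with ergodicity in degree $0$, they show that $H^i(\Gamma,\R)\to H^i(\Gamma,L^0(Z,\R))$ is onto for $i\le j$. The maps $\theta^\Gamma$ fix constant cocycles, so they act as the identity on these groups. By Lemma~\ref{lem:descent}, the map $H^i(\Gamma,\R)\to H^i(\cR,\R)$ is bijective for $i\le j$ and injective for $i=j+1$.

With coefficients $\Z$, the natural map is bijective in degrees $j$ and $j+1$, by Theorem~\ref{th:count}. The sequence $0\to\Z\to\R\to\T\to0$ remains exact after applying $L^0(X,\cdot)$. The five lemma, applied to the two long exact sequences, gives the statement for $\T$.
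\end{proof}

\end{document}
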